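\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\QQ{\mathbb Q}
\def\Q{{\bf Q}}
\def\RP{{\bf RP}}
\def\LL{\mathcal L}
\def\fA{\mathfrak A}
\def\fO{\mathfrak O}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Classifying topological characteristic factors]{The isomorphism problem for topological characteristic factors of minimal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The topological characteristic factors of a minimal system along cubes are pro-nilsystems. We classify pro-nilsystems of every step by a countable invariant, the nil-spectrum, which extends the Halmos--von Neumann theorem. We then show that from step two on their conjugacy relation is complete analytic, hence not Borel, although it is strictly simpler than graph isomorphism. The examples are uniquely ergodic affine maps. In particular, the anti-classification theorem of Foreman, Rudolph and Weiss already holds for transformations with quasi-discrete spectrum of order two.
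\end{abstract}

\maketitle

\section{Introduction}

Our starting points are the theorem of Cai and Shao on topological characteristic factors along cubes \cite{CS} and the structure theorem of Host and Kra \cite{HK05}. Both reduce questions about a general system to its pro-nilfactors. The first of these factors is a rotation, which is completely described by its eigenvalues. Here we find a complete invariant for all the higher factors, and we measure how hard it is to compare two of them.

\subsection{The isomorphism problem in ergodic theory}\
\medskip

Halmos and von Neumann \cite{HvN} proved that an ergodic system with discrete spectrum is determined by its countable group of eigenvalues. In particular, isomorphism of such systems is a Borel relation. Abramov \cite{Ab} extended their theorem to totally ergodic systems with quasi-discrete spectrum. These are the unipotent affine maps of compact connected abelian groups and their inverse limits. Hahn and Parry \cite{HP} gave the topological version, and Parry \cite{Pa} showed that isomorphisms between ergodic nilflows are affine.

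For general ergodic transformations there are two obstructions; see the survey \cite{Fo}. Foreman and Weiss \cite{FW} proved that they cannot be classified by countable structures. Foreman, Rudolph and Weiss \cite{FRW} proved that the ergodic transformations isomorphic to their inverses form a complete analytic set, so that isomorphism is not Borel. Their examples come from an elaborate symbolic construction.

\subsection{Topological characteristic factors and pro-nilsystems}\
\medskip

Every minimal system $(X,T)$ has a maximal $d$-step pro-nilfactor $Z_d(X)$, which can be read off from its dynamical cubes \cite{HKM,SY}. By \cite{CS}, the factor $Z_{d-1}(X)$ is characteristic along cubes of dimension $d$, up to proximal extensions. Glasner, Huang, Shao, Weiss and Ye \cite{GHSWY} proved that pro-nilfactors are also characteristic along arithmetic progressions, up to almost one-to-one extensions.

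Minimal systems in general are very hard to classify. On the Cantor set their conjugacy relation is not Borel \cite{Deka}, and is in fact as complicated as graph isomorphism \cite{Dai}. On the torus it is not classifiable by countable structures \cite{Pe}. Pro-nilsystems are the structured part of the theory, and one may hope that they behave like rotations. This raises two questions. Do they have a countable complete invariant? Is their conjugacy relation Borel? We show that the answers are yes and no.

\subsection{The nil-spectrum and main results of the paper}\
\medskip

For $d\in\N\cup\{\infty\}$ let $\LL_d$ be the class of finitely generated torsion-free nilpotent groups of class at most $d$. Each such group $\Gamma$ is a lattice in a connected, simply connected nilpotent Lie group $G_\Gamma$. Put $M_\Gamma=G_\Gamma/\Gamma$. A homomorphism $\phi:\Gamma\to\Gamma'$ induces maps $G_\Gamma\to G_{\Gamma'}$ and $M_\Gamma\to M_{\Gamma'}$, also denoted by $\phi$.

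\begin{de}\label{de-spec}
Let $(X,T)$ be a minimal system. A {\em $\Gamma$-eigenfunction} is a pair $(f,g)$, where $f:X\to M_\Gamma$ is continuous, $g\in G_\Gamma$, and $f\circ T=gf$. Its {\em class} is
$$[f,g]=\{(hf,hgh^{-1}):h\in G_\Gamma\}.$$
Let $\Sigma_\Gamma(X)$ be the set of classes. The {\em eigenvalue} $\rho[f,g]$ is the conjugacy class of $g$. For $\phi:\Gamma\to\Gamma'$ put $\phi_*[f,g]=[\phi f,\phi g]$.

The {\em nil-spectrum} $\Sigma^d(X)$ consists of the sets $\Sigma_\Gamma(X)$, $\Gamma\in\LL_d$, together with the maps $\rho$ and $\phi_*$. An {\em isomorphism} of nil-spectra is a family of bijections $\Sigma_\Gamma(X)\to\Sigma_\Gamma(Y)$ that preserve $\rho$ and commute with all $\phi_*$.
\end{de}

For example, $\rho$ identifies $\Sigma_\Z(X)$ with the group of $t\in\R$ such that $e^{2\pi it}$ is a continuous eigenvalue. So for $d=1$ the next result is the topological Halmos--von Neumann theorem.

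\begin{thm}\label{thm-A}
Let $d\in\N\cup\{\infty\}$, and let $X,Y$ be minimal systems.
\begin{enumerate}
\item $Z_d(X)$ and $Z_d(Y)$ are conjugate if and only if $\Sigma^d(X)\cong\Sigma^d(Y)$.
\item $\Sigma^d(X)$ is a countable structure that depends on $X$ in a Borel way.
\end{enumerate}
In particular, $d$-step pro-nilsystems are classifiable by countable structures.
\end{thm}

The Host--Kra factors of an ergodic system are pro-nilsystems \cite{HK05}, and measurably isomorphic pro-nilsystems are conjugate \cite[Appendix A]{HKM}. Thus Theorem \ref{thm-A} also classifies the Host--Kra factors.

The second obstruction, on the other hand, appears at step two, and again at every later step. Trees are always nonempty subtrees of $\N^{<\N}$.

\begin{thm}\label{thm-B}
Let $2\le d<\infty$. There are Borel maps $\tau\mapsto X_\tau$ and $\tau\mapsto X'_\tau$ from trees to affine $d$-step pro-nilsystems, all with the same factor $Z_{d-1}$, such that the following are equivalent:
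\begin{enumerate}
\item $\tau$ has an infinite branch;
\item $X_\tau$ and $X'_\tau$ are conjugate;
\item $X_\tau$ and $X'_\tau$ are measurably isomorphic.
\end{enumerate}
For $d=2$, these conditions hold if and only if $X_\tau$ is conjugate to its inverse, and if and only if it is measurably isomorphic to its inverse.
\end{thm}

Equality of countable sets is a Borel relation. So for $d\ge2$ the maps $\phi_*$ cannot be dropped from Definition \ref{de-spec}. More generally, no countable set of ``higher order eigenvalues'' in a Polish space, computed in a Borel way, is a complete invariant. We also obtain an upper bound.

\begin{thm}\label{thm-C}
For $2\le d\le\infty$, conjugacy of $d$-step pro-nilsystems is complete analytic. It is Borel reducible to isomorphism of countable graphs, but not conversely.
\end{thm}

The proof of Theorem \ref{thm-B} is algebraic and independent of the other results. It gives a short proof of the theorem of \cite{FRW}, inside the class treated by Abramov.

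\begin{cor}\label{cor-main}\
\begin{enumerate}
\item There is a Borel map $\tau\mapsto S_\tau$ from trees to ergodic transformations of $[0,1]$ with quasi-discrete spectrum of order two, all with the same eigenvalues, such that $S_\tau\cong S_\tau^{-1}$ if and only if $\tau$ has an infinite branch.
\item Conjugacy and measurable isomorphism are complete analytic on the set of minimal affine homeomorphisms $x\mapsto Lx+b$ of $(\R/\Z)^{\N}$ with $(L-1)^3=0$.
\end{enumerate}
\end{cor}

Several ingredients have earlier sources. Lemma \ref{lem-rigid} is a local form of Parry's rigidity \cite{Pa}. The coding of trees in torsion-free groups by infinite divisibility is in the spirit of Hjorth \cite{Hj} and Downey and Montalb\'an \cite{DM}. The closest work on the algebraic side is \cite{BLP,Lu,CL}. There, equivalence of extensions of two fixed countable abelian groups is shown to be a Borel relation whose complexity can be arbitrarily high. The last part of Theorem \ref{thm-C} uses the method of potential Scott sentences of Ulrich, Rast and Laskowski \cite{URL}.

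Our results separate step one from the higher steps, but they do not separate the higher steps from one another.

\begin{ques}
Let $d\ge2$. Is conjugacy of $(d+1)$-step pro-nilsystems Borel reducible to conjugacy of $d$-step pro-nilsystems?
\end{ques}

\section{Preliminaries}

We write $\T$ for the unit circle and $\Z_+$ for $\N\cup\{0\}$. A {\em system} is a homeomorphism of a compact metric space.

\subsection{Cubes and pro-nilfactors}\
\medskip

A {\em $d$-step nilsystem} is a translation on $L/\Delta$, where $L$ is a nilpotent Lie group of class at most $d$ and $\Delta$ is a discrete cocompact subgroup. A {\em $d$-step pro-nilsystem} is an inverse limit of a sequence of minimal $d$-step nilsystems. For $d=\infty$ there is no bound on the steps. A nilsystem that is ergodic for its Haar measure is minimal, and a minimal nilsystem is uniquely ergodic \cite{HK18}.

For a minimal system $(X,T)$ put
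$$\Q^{[k]}(X)=\overline{\{(T^{{\bf n}\cdot\epsilon}x)_{\epsilon\in\{0,1\}^k}:x\in X,\ {\bf n}\in\Z^k\}}.$$
Let $\RP^{[d]}=\{(x,y):(x,y,\ldots,y)\in\Q^{[d+1]}(X)\}$ and $\RP^{[\infty]}=\bigcap_d\RP^{[d]}$.

\begin{thm}\cite{HKM,SY,DDMSY}\label{thm-RP}
Let $X$ be minimal and $d\in\N\cup\{\infty\}$. Then $\RP^{[d]}$ is a closed invariant equivalence relation, and $Z_d(X)=X/\RP^{[d]}$ is the maximal $d$-step pro-nilfactor of $X$.
\end{thm}

Suppose that $L/\Delta$ is minimal and that $L$ is generated by its identity component and the translating element. Then $Z_k(L/\Delta)=L/L_{k+1}\Delta$, where $(L_j)$ is the lower central series \cite{HK18}. It is clear from the definitions that $Z_k$ commutes with inverse limits.

\subsection{Nilmanifolds}\
\medskip

The class $\LL_\infty$ has countably many isomorphism types. We fix one group of each type and identify every other group with its representative by some isomorphism. We use the following standard facts, where $G=G_\Gamma$ and $g^t=\exp(t\log g)$. See \cite{CG} for (N1) and (N2), and \cite{AGH,Le,Ra} for (N3).

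\begin{enumerate}
\item[(N1)] In exponential coordinates the multiplication of $G$ is polynomial. Centralizers in $G$ are connected, and conjugacy classes are closed.
\item[(N2)] Let $Z$ be the center of $\Gamma$. Then $\Gamma/Z$ is torsion-free, $G_Z$ is the center of $G$, and $G_{\Gamma/Z}=G/G_Z$. The map $M_\Gamma\to M_{\Gamma/Z}$ is a principal $M_Z$-bundle.
\item[(N3)] The closure of $\{g^t\Gamma:t\in\R\}$ is $H\Gamma/\Gamma\cong M_{H\cap\Gamma}$, where $H$ is a closed connected subgroup that contains all $g^t$ and in which $H\cap\Gamma$ is cocompact. The flow $(g^t)$ is minimal on this closure. If $\Gamma\in\LL_d$, every orbit closure of the single translation $g$ is a minimal $d$-step nilsystem.
\end{enumerate}

The next lemma is also known (cf.\ \cite{Le}). We include the proof because the step matters here.

\begin{lem}\label{lem-embed}
Let $d\in\N$. Every minimal $d$-step nilsystem is conjugate to a subsystem of $(M_\Gamma,g)$ for some $\Gamma\in\LL_d$ and $g\in G_\Gamma$.
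\end{lem}

\begin{proof}
Let the system be $(L/\Delta,a)$. Let $\widetilde L$ be the universal cover of the identity component of $L$, and let $\mathfrak l$ be its Lie algebra. Any product of $d$ operators of the form $\Ad(h)-1$, $h\in L$, vanishes on $\mathfrak l$. The derivations $\delta=\log\Ad(a)$ and $\operatorname{ad}\xi$, $\xi\in\mathfrak l$, are polynomials without constant term in such operators. Hence the group $G=\widetilde L\rtimes\R$, where $t$ acts by $e^{t\delta}$, has class at most $d$.

The cocompact subgroup $G'=\widetilde L\rtimes\Z$ acts on $L/\Delta$, with the generator $g$ of $\Z$ acting as $a$. Its orbits are open and $a$-invariant, so it is transitive by minimality. The stabilizer $\Gamma$ of a point is discrete and cocompact in $G'$, hence in $G$. Thus $G=G_\Gamma$ and $L/\Delta\cong G'/\Gamma\subset M_\Gamma$.
\end{proof}

\subsection{Borel reducibility}\
\medskip

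We refer to \cite{Ke,Gao}. An analytic set is {\em complete} if every analytic set is a Borel preimage of it. A complete analytic set is not Borel. The set of trees with an infinite branch is complete analytic.

An equivalence relation $E$ is {\em Borel reducible} to $F$ if there is a Borel map $\Phi$ with $xEy\Leftrightarrow\Phi(x)F\Phi(y)$. It is {\em classifiable by countable structures} if it is Borel reducible to isomorphism of structures on $\N$ in some countable language. This is equivalent to being Borel reducible to isomorphism of countable graphs.

Let $\sigma$ be the shift on $\Omega=(\T^\N)^\Z$. Let $\mathcal M$ be the set of minimal subsets of $\Omega$, a Borel subset of the hyperspace $\mathcal K(\Omega)$. Every minimal system is conjugate to a member of $\mathcal M$, and all our Borel statements refer to this coding. The maps $X\mapsto\Q^{[k]}(X)$ are Borel, so the $d$-step pro-nilsystems form a Borel subset of $\mathcal M$.

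\section{Classification by the nil-spectrum}

In this section we prove Theorem \ref{thm-A} and the upper bounds in Theorem \ref{thm-C}. Throughout, $X$ and $Y$ are minimal and $d\in\N\cup\{\infty\}$.

\subsection{Eigenfunctions}

\begin{lem}\label{lem-fiber}
We have $(x,y)\in\RP^{[d]}$ if and only if $f(x)=f(y)$ for every $\Gamma\in\LL_d$ and every $\Gamma$-eigenfunction $(f,g)$.
\end{lem}

\begin{proof}
By (N3), $f(X)$ is a nilsystem of step at most $d$, so $f$ factors through $Z_d(X)$. Conversely, the factor maps to such nilsystems separate the points of $Z_d(X)$. By Lemma \ref{lem-embed}, each of them may be viewed as an eigenfunction.
\end{proof}

\begin{lem}\label{lem-rigid}
Each class is relatively open in the set of all $\Gamma$-eigenfunctions, regarded as a subset of $C(X,M_\Gamma)\times G_\Gamma$. Hence $\Sigma_\Gamma(X)$ is countable.
\end{lem}

\begin{proof}
Since $\Gamma$ is discrete and cocompact, there is a bounded open neighborhood $U$ of $e$ such that $(u,z)\mapsto(uz,z)$ maps $U\times M_\Gamma$ homeomorphically onto a neighborhood of the diagonal.

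Let $(f',g')$ be sufficiently close to $(f,g)$. Then $f'(x)=u(x)f(x)$, where $u:X\to U$ is continuous and uniformly close to $e$. The elements $u(Tx)$ and $g'u(x)g^{-1}$ both lie in $U$, and both send $f(Tx)$ to $f'(Tx)$. So they are equal, and
$$u(T^nx)=(g')^nu(x)g^{-n}\qquad(n\in\Z).$$
By (N1) the right side is a polynomial in $n$. It is bounded, hence constant. By minimality $u$ is a constant $h$, and $(f',g')=(hf,hgh^{-1})$. Countability follows because $C(X,M_\Gamma)\times G_\Gamma$ is separable and metrizable.
\end{proof}

\begin{lem}\label{lem-axioms}
The nil-spectrum has the following properties.
\begin{enumerate}
\item The projections induce a bijection $\Sigma_{\Gamma\times\Gamma'}\to\Sigma_\Gamma\times\Sigma_{\Gamma'}$.
\item If $\Gamma$ is abelian, then $\rho$ is injective on $\Sigma_\Gamma$.
\item Let $Z$ be the center of $\Gamma$, let $\pi:\Gamma\to\Gamma/Z$ be the quotient map, and let $m:Z\times\Gamma\to\Gamma$ be the multiplication. If $\pi_*a=\pi_*a'$, then $a'=m_*(z,a)$ for some $z\in\Sigma_Z$.
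\end{enumerate}
\end{lem}

\begin{proof}
(1) is immediate. For (2), two eigenfunctions with the same eigenvalue differ by a continuous invariant function, which is constant.

For (3), since $G_\Gamma\to G_{\Gamma/Z}$ is onto, we can choose representatives $(f,g)$ of $a$ and $(f',g')$ of $a'$ with $\pi f=\pi f'$ and $\pi g=\pi g'$. By (N2), $f'=uf$ and $g'=cg$, where $u:X\to M_Z$ is continuous and $c\in G_Z$. Then $u\circ T=cu$, and we take $z=[u,c]$.
\end{proof}

\subsection{Completeness of the invariant}\
\medskip

An isomorphism of nil-spectra matches eigenfunctions only up to constants. The main point is that infinitely many constants can be chosen coherently.

\begin{proof}[Proof of Theorem \ref{thm-A}(1)]
By Lemma \ref{lem-fiber}, $\Sigma^d(X)\cong\Sigma^d(Z_d(X))$. This gives one direction. For the other, let $\theta:\Sigma^d(X)\to\Sigma^d(Y)$ be an isomorphism.

\medskip
\noindent{\bf Step 1: embedding $Z_d(X)$ in a minimal flow.}
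Fix $x_0\in X$. By Lemma \ref{lem-rigid} we can list representatives $(f_i,g_i)$, $i\in\N$, of all classes in $\Sigma^d(X)$. Say $f_i$ takes values in $M_{\Gamma_i}$. We may assume that $f_i(x_0)=e\Gamma_i$. Put
$$F_n=(f_1,\ldots,f_n),\qquad h_n=(g_1,\ldots,g_n).$$
Apply (N3) to $h_n$ and $\Gamma_1\times\cdots\times\Gamma_n$. We get a connected subgroup $H_n$ with lattice $\Delta_n\in\LL_d$, such that $(h_n^t)$ is minimal on $M_{\Delta_n}$. Since $x_0$ has a dense orbit, $F_n(X)\subset M_{\Delta_n}$. So we may regard $(F_n,h_n)$ as a $\Delta_n$-eigenfunction.

For $m\ge n$ the coordinate projection maps $M_{\Delta_m}$ into $M_{\Delta_n}$. Comparing tangent spaces, we see that it maps $H_m$ into $H_n$. It therefore gives a homomorphism $\phi_{m,n}:\Delta_m\to\Delta_n$ that sends $(F_m,h_m)$ to $(F_n,h_n)$. In the same way, the last coordinate gives $\psi_n:\Delta_n\to\Gamma_n$, which sends $(F_n,h_n)$ to $(f_n,g_n)$.

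Let $M=\varprojlim M_{\Delta_n}$, with the minimal flow $h^t=(h_n^t)_n$. The map $F=(F_n)_n:X\to M$ intertwines $T$ with $h^1$. By Lemma \ref{lem-fiber}, the system $(F(X),h^1)$ is conjugate to $Z_d(X)$.

\medskip
\noindent{\bf Step 2: embedding $Z_d(Y)$ in the same flow.}
Let
$$E_n=\{F':Y\to M_{\Delta_n}\ :\ (F',h_n)\in\theta[F_n,h_n]\}.$$
This set is nonempty because $\theta$ preserves $\rho$. It is a single orbit of the centralizer $C_n$ of $h_n$ in $H_n$. Since $\theta$ commutes with $(\phi_{m,n})_*$, we have $\phi_{m,n}(E_m)\subset E_n$.

Fix $n$. The set $\phi_{m,n}(E_m)$ is an orbit of the group $\phi_{m,n}(C_m)$. By (N1) these groups are connected Lie subgroups of $H_n$, and they decrease with $m$. Their dimensions stabilize, so the groups stabilize. The nested orbits $\phi_{m,n}(E_m)$ are therefore eventually equal to a nonempty set $E_n^*$.

Now $\phi_{n+1,n}(E_{n+1}^*)=E_n^*$ for every $n$. So we can choose a compatible sequence $F'_n\in E_n^*$. It defines a map $F':Y\to M$ that intertwines the transformation of $Y$ with $h^1$. Every class in $\Sigma^d(Y)$ has the form
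$$\theta[f_n,g_n]=(\psi_n)_*\theta[F_n,h_n]=[\psi_nF'_n,g_n].$$
By Lemma \ref{lem-fiber}, the system $(F'(Y),h^1)$ is conjugate to $Z_d(Y)$.

\medskip
\noindent{\bf Step 3: comparing the images.}
The set $\bigcup_{0\le t\le1}h^tF(X)$ is closed and invariant under the flow, so it equals $M$. Hence $h^tF(X)$ meets $F'(Y)$ for some $t$. Both sets are minimal for $h^1$, so they coincide. Then $h^t$ is the required conjugacy.
\end{proof}

\subsection{The invariant is Borel}\
\medskip

Fix a countable base of each $G_\Gamma$. We regard $\Sigma^d(X)$ as a structure in the countable language that has
\begin{itemize}
\item a unary predicate for each set $\Sigma_\Gamma$;
\item a binary relation for the graph of each $\phi_*$;
\item a unary predicate ``$\rho(a)$ meets $O$'' for each basic open set $O\subset G_\Gamma$.
\end{itemize}
Conjugacy classes are closed, so the predicates of the last kind determine $\rho$. Thus isomorphisms of these structures are exactly isomorphisms of nil-spectra.

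\begin{proof}[Proof of Theorem \ref{thm-A}(2)]
Countability is Lemma \ref{lem-rigid}. Let $P_\Gamma=\mathcal K(\Omega\times M_\Gamma)\times G_\Gamma$. Let $\mathcal E_\Gamma$ be the set of $(X,K,g)\in\mathcal M\times P_\Gamma$ such that $K$ is the graph of a function with domain $X$ and $(\sigma\times g)K=K$. This set is Borel, and its section over $X$ is the space of $\Gamma$-eigenfunctions of $X$. On this section, convergence of graphs is the same as uniform convergence.

By Lemma \ref{lem-rigid}, each section is a countable union of relatively open $G_\Gamma$-orbits. In particular it is $\sigma$-compact. Let $(U_j)$ be a base of $P_\Gamma$. The Borel set $\mathcal E_\Gamma\cap(\mathcal M\times U_j)$ has $\sigma$-compact sections. By the Arsenin--Kunugui theorem \cite[Theorem 18.18]{Ke}, it has a Borel projection and a Borel selector $s_{\Gamma,j}$. Off this projection, let $s_{\Gamma,j}(X)$ be the constant eigenfunction $(e\Gamma,e)$. Since classes are open, the sequence $(s_{\Gamma,j}(X))_j$ meets every class.

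The $\sigma$-compact group $G_\Gamma$ acts continuously on $P_\Gamma$, so its orbit relation is Borel. The maps $P_\Gamma\to P_{\Gamma'}$ induced by homomorphisms are continuous. Keep the pair $(\Gamma,j)$ if $s_{\Gamma,j}(X)$ is not equivalent to $s_{\Gamma,i}(X)$ for any $i<j$. The kept pairs form an infinite set that carries a copy of $\Sigma^d(X)$. This set and all the relations on it depend on $X$ in a Borel way. Listing the kept pairs in a fixed order gives a structure on $\N$.
\end{proof}

\subsection{Comparison with graph isomorphism}\
\medskip

Call a countable structure in the above language {\em admissible} if its sets $\Sigma_\Gamma$ partition the universe, its binary relations define a functor $\Gamma\mapsto\Sigma_\Gamma$, and it satisfies Lemma \ref{lem-axioms}. Here $\rho(a)$ is understood as the set of unary predicates that hold at $a$. Admissibility is a Borel condition.

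\begin{prop}\label{prop-notcomplete}
Isomorphism of countable linear orders is not Borel reducible to isomorphism of admissible structures.
\end{prop}

\begin{proof}
For an admissible $\fA$, let $\fO(\fA)$ be its set of orbits under $\Aut(\fA)$, with the induced sets $O_\Gamma$, maps $\phi_*$ and unary predicates.

\medskip
\noindent{\bf Claim 1:} {\em If $\fO(\fA)\cong\fO(\fA')$, then $\fA\cong\fA'$.}

By Lemma \ref{lem-axioms}(1), a finite tuple may be viewed as a single element over a product group. Match a tuple of $\fA$ with a tuple of $\fA'$ if their orbits correspond. The equation $b=\phi_*a$ holds if and only if the orbit of $(a,b)$ lies in the range of $({\rm id},\phi)_*$. So matched tuples satisfy the same atomic formulas.

Suppose that $\bar a$ is matched with $\bar a'$, and let $b\in\fA$. The tuple $(\bar a,b)$ is matched with some $(\bar a'',b'')$. Projecting, we see that $\bar a''$ lies in the orbit of $\bar a'$. After applying an automorphism we may assume that $\bar a''=\bar a'$. By symmetry the matching is a back-and-forth system, which proves the claim.

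\medskip
\noindent{\bf Claim 2:} {\em $\fO(\fA)$ satisfies parts (2) and (3) of Lemma \ref{lem-axioms}, and also part (1) when one factor is abelian.}

If $Z$ is abelian, every automorphism fixes $\Sigma_Z$ pointwise by (2). So $O_Z=\Sigma_Z$ and $O_{Z\times\Gamma}=O_Z\times O_\Gamma$. Two orbits with the same image under $\pi_*$ have representatives with the same image. So (3) passes to $\fO(\fA)$, and the claim follows.

\medskip

Any structure with the properties in Claim 2, countable or not, has cardinality at most $2^{\aleph_0}$. Indeed, $|O_Z|\le2^{\aleph_0}$ for abelian $Z$, and $|O_\Gamma|\le|O_Z|\,|O_{\Gamma/Z}|$ when $Z$ is the center of $\Gamma$. The bound follows by induction on the class of $\Gamma$.

Now name each orbit by its canonical Scott formula; see \cite{Gao,URL}. Then the set $\fO(\fA)$ depends only on the isomorphism type of $\fA$, and it is computed absolutely. Suppose that $\Phi$ is a Borel reduction as in the statement. By Shoenfield's absoluteness theorem, it remains such a reduction in every forcing extension.

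Let $\alpha$ be an infinite ordinal. In a forcing extension where $\alpha$ is countable, choose an order $L$ on $\N$ of type $\alpha$ and form $\fO_\alpha=\fO(\Phi(L))$. Two mutually generic extensions give the same set. Hence $\fO_\alpha$ belongs to the ground model and does not depend on the extension. The properties in Claim 2 are absolute, so $|\fO_\alpha|\le2^{\aleph_0}$ in the ground model.

Structures of bounded cardinality have only a set of isomorphism types. So $\fO_\alpha\cong\fO_\beta$ for some $\alpha<\beta$. In an extension where $\beta$ is countable, Claim 1 now shows that $\alpha$ and $\beta$ are isomorphic linear orders. This is a contradiction.
\end{proof}

\section{Conjugacy is not Borel}

We first recall the classification of affine systems. Then we code trees by extensions of abelian groups, and extensions by affine systems.

\subsection{Affine systems}\
\medskip

Let $D$ be a countable torsion-free abelian group. Let $N$ be an endomorphism of $D$ with $N^d=0$, and let $\eta:D\to\T$ be a character that is injective on $\ker N$. Let $X(D,N,\eta)$ be the dual group $\widehat D$ with the affine homeomorphism
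$$(Tx)(\gamma)=\eta(\gamma)\,x(\gamma+N\gamma).$$
It preserves Haar measure. Writing $\chi_\gamma(x)=x(\gamma)$, we have
\begin{equation}\label{eq-chi}
\chi_\gamma\circ T=\eta(\gamma)\,\chi_{N\gamma}\,\chi_\gamma .
\end{equation}
The following lemma is essentially due to Abramov \cite{Ab} and to Hahn and Parry \cite{HP}.

\begin{lem}\label{lem-affine}\
\begin{enumerate}
\item $X(D,N,\eta)$ is a uniquely ergodic $d$-step pro-nilsystem. Its group of eigenvalues is $\eta(\ker N)$, and its factor $Z_k$ is $X(\ker N^k,N,\eta)$.
\item For $X(D,N,\eta)$ and $X(D',N',\eta')$, conjugacy and measurable isomorphism are both equivalent to the existence of an isomorphism $\phi:D\to D'$ such that $\phi N=N'\phi$, and $\eta'\phi=\eta$ on $\ker N$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with a claim.

\medskip
\noindent{\bf Claim:} {\em If $0\ne F\in L^2(\widehat D)$ and $F\circ T=c\chi_\delta F$ with $|c|=1$, then $F$ is a multiple of a character $\chi_\gamma$ with $N\gamma=\delta$ and $\eta(\gamma)=c$.}

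By \eqref{eq-chi}, $|\widehat F|$ is constant along the orbits of $\gamma\mapsto\gamma+N\gamma-\delta$. These orbits are polynomial sequences in $D\otimes\QQ$, so each is a fixed point or is infinite. Hence $\widehat F$ is supported on $\{\gamma:N\gamma=\delta\}$, which is a coset of $\ker N$. By \eqref{eq-chi} again, $\eta=c$ on the support. Since $\eta$ is injective on the coset, the claim follows.

\medskip

(1) Taking $\delta=0$ in the claim gives ergodicity and the eigenvalues. The group $D$ is an increasing union of finitely generated $N$-invariant subgroups. Their duals are tori with ergodic unipotent affine maps, and these are minimal $d$-step nilsystems. Minimality and unique ergodicity pass to the inverse limit.

On such a torus, let $L$ be generated by $T$ and the translations. For $k\ge1$, the group $L_{k+1}$ consists of the translations by characters of the form $b\circ N^k$. These form the annihilator of $\ker N^k$, which gives the formula for $Z_k$.

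(2) A measurable isomorphism induces an equivariant algebra isomorphism $J:L^\infty(\widehat D)\to L^\infty(\widehat{D'})$. Use \eqref{eq-chi}, the claim, and induction on the least $k$ with $N^k\gamma=0$. We find that $J\chi_\gamma$ is a multiple of a character $\chi_{\phi\gamma}$. The same applies to $J^{-1}$, so $\phi$ is a group isomorphism. Both required identities follow from \eqref{eq-chi}.

Conversely, given $\phi$, we may assume that $(D,N)=(D',N')$ and that $\eta/\eta'$ is trivial on $\ker N$. Then $\eta/\eta'=b\circ N$ for some $b\in\widehat D$, and $x\mapsto bx$ is a conjugacy. Finally, a conjugacy is a measurable isomorphism by unique ergodicity.
\end{proof}

\subsection{Trees and extensions}\
\medskip

Let $S=\N^{<\N}$. For a tree $\tau$, let $\tau_n$ be the set of its nodes of length $n$. Let $V$ be the space of finitely supported functions $S\to\QQ$, with its standard basis $(e_s)$. Let $W$ be the $\QQ$-vector space with basis $(c_n)_{n\in\Z_+}$. Define a linear map $\ell:V\to W$ by $\ell e_s=c_{|s|}$. For $v\in V$ put
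$$\partial v(s)=v(s)-\sum_{j\in\N}v(s^\frown j).$$

Choose odd primes $p_s,q_s$, $s\in S$, all distinct. Write $\Z_{(p)}$ for the ring of rationals with denominator prime to $p$. Define
$$B=\{v\in V:\ v(s)\in\Z_{(p_s)}\text{ and }\partial v(s)\in\Z_{(q_s)}\text{ for all }s\in S\},\qquad A=B\cap\ker\ell .$$
For $k\in\Z_+$ and $j\in\N$ one checks directly that
\begin{equation}\label{eq-lift}
p_s^{-k}e_t\in B\quad\text{if }t\ne s,\qquad\qquad q_s^{-k}(e_t+e_{t^\frown j})\in B\quad\text{if }|t|=|s|.
\end{equation}

For a tree $\tau$, let $C_\tau$ be the $\Z[1/2]$-submodule of $W$ generated by the elements
$$p_s^{-k}c_n\quad(s\in S\setminus\tau_n),\qquad\qquad q_s^{-k}(c_n+c_{n+1})\quad(s\in S,\ |s|=n),$$
where $n,k\in\Z_+$. If $s\notin\tau_n$, then there is $t\in S$ of length $n$ with $t\ne s$. (For $n=0$ this uses $\emptyset\in\tau$.) So \eqref{eq-lift} gives $C_\tau\subset\ell(B)$. Put $B_\tau=B\cap\ell^{-1}(C_\tau)$. We obtain an exact sequence of torsion-free $\Z[1/2]$-modules
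\begin{equation}\label{eq-ext}
0\longrightarrow A\longrightarrow B_\tau\stackrel{\ell}{\longrightarrow}C_\tau\longrightarrow0,
\end{equation}
in which $A$ does not depend on $\tau$.

\begin{lem}\label{lem-tree}
The sequence \eqref{eq-ext} splits if and only if $\tau$ has an infinite branch.
\end{lem}

\begin{proof}
Let $b$ be an infinite branch. By \eqref{eq-lift}, the linear map $c_n\mapsto e_{b|n}$ sends every generator of $C_\tau$ into $B$. So it splits \eqref{eq-ext}.

Conversely, let $r:C_\tau\to B_\tau$ be a homomorphism with $\ell r={\rm id}$, and put $v_n=r(c_n)$. If $s\notin\tau_n$, then $p_s^{-k}v_n\in B$ for all $k$, so $v_n(s)=0$. Thus $v_n$ is supported on $\tau_n$, and in particular $v_0=e_\emptyset$. If $|s|=n$, then $q_s^{-k}(v_n+v_{n+1})\in B$ for all $k$, so $\partial(v_n+v_{n+1})(s)=0$. This says that
$$v_n(s)=\sum_{j\in\N}v_{n+1}(s^\frown j).$$
Hence every node in the support of $v_n$ has a child in the support of $v_{n+1}$. Starting from $\emptyset$, we obtain an infinite branch of $\tau$.
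\end{proof}

\subsection{Proofs of Theorems \ref{thm-B} and \ref{thm-C}}

\begin{proof}[Proof of Theorem \ref{thm-B}]
On the countable $\QQ$-vector space $D^*=(V\oplus W)\oplus W^{d-1}$ define
$$N\big((v,w),w_1,\ldots,w_{d-1}\big)=\big((0,0),\ \ell v+w,\ w_1,\ldots,w_{d-2}\big).$$
Then $N^d=0$, and $N^{d-1}$ places $\ell v+w$ in the last coordinate. Fix an injective character $\eta$ of $D^*$. Consider the $N$-invariant subgroups
$$D_\tau=(B_\tau\oplus0)\oplus W^{d-1},\qquad D'_\tau=(A\oplus C_\tau)\oplus W^{d-1},$$
and put $X_\tau=X(D_\tau,N,\eta)$ and $X'_\tau=X(D'_\tau,N,\eta)$.

In both groups the kernel of $N^{d-1}$ is $(A\oplus0)\oplus W^{d-1}$. By Lemma \ref{lem-affine}(1), all these systems have the same factor $Z_{d-1}$. The kernel $\Lambda$ of $N$ is also the same in all these groups. Since $\eta$ is injective, Lemma \ref{lem-affine}(2) shows that conditions (2) and (3) of the theorem both say that there is an isomorphism
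\begin{equation}\label{eq-phi}
\phi:D'_\tau\to D_\tau\quad\text{with}\quad\phi N=N\phi,\quad\phi|_\Lambda={\rm id}.
\end{equation}

If $r$ splits \eqref{eq-ext}, we take $\phi(a,c)=(a+rc,0)$ on the first summand and the identity on $W^{d-1}$. Conversely, let $\phi$ satisfy \eqref{eq-phi}. For $c\in C_\tau\subset D'_\tau$, let $r(c)$ be the $B_\tau$-coordinate of $\phi(c)$. Since $N^{d-1}c\in\Lambda$, we have
$$N^{d-1}\phi(c)=\phi(N^{d-1}c)=N^{d-1}c.$$
This means that $\ell r(c)=c$. By Lemma \ref{lem-tree}, conditions (1)--(3) are equivalent.

\medskip

Next let $d=2$. The inverse of $X_\tau$ is $X(D_\tau,-N,\eta^-)$, where $\eta^-(\gamma)=\eta(N\gamma-\gamma)$. So $X_\tau$ is isomorphic to its inverse, in either sense, if and only if $D_\tau$ has an automorphism $\phi$ with
$$\phi N=-N\phi,\qquad\phi|_\Lambda=-{\rm id}.$$
If $r$ splits \eqref{eq-ext}, then $D_\tau=\Lambda\oplus r(C_\tau)$, and we take $\phi=(-{\rm id})\oplus{\rm id}$.

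Conversely, suppose that $\phi$ is given. Since $ND_\tau\subset\Lambda$, we have $N\phi=-\phi N=N$. The endomorphism $P=\frac12({\rm id}+\phi)$ of $D_\tau$ vanishes on $\Lambda$ and satisfies $NP=N$. It therefore induces a homomorphism from $D_\tau/\Lambda\cong C_\tau$ to $D_\tau$, whose $B_\tau$-coordinate splits \eqref{eq-ext}.

\medskip

It remains to code the systems in $\mathcal M$. Enumerate $D^*=\{\gamma_j:j\in\N\}$. Define an equivariant embedding $\iota_\tau:X_\tau\to\Omega$ by
$$\iota_\tau(x)(n,j)=\begin{cases}\chi_{\gamma_j}(T^nx)&\text{if }\gamma_j\in D_\tau,\\1&\text{otherwise.}\end{cases}$$
For each $j$ the set $\{\tau:\gamma_j\in D_\tau\}$ is open. So the image of the trivial character under $\iota_\tau$ is a Borel function of $\tau$. Its orbit closure $\iota_\tau(X_\tau)$ is then a Borel function of $\tau$ as well. The same argument applies to $X'_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C}]
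By Theorem \ref{thm-A}, conjugacy is Borel reducible to graph isomorphism, and in particular it is analytic. By Theorem \ref{thm-B} for step two, it is complete analytic.

Suppose that graph isomorphism were Borel reducible to conjugacy. Then so would be isomorphism of linear orders. Composing with $X\mapsto\Sigma^d(X)$, whose values are admissible by Lemma \ref{lem-axioms}, would contradict Proposition \ref{prop-notcomplete}.
\end{proof}

\subsection{The interval and the infinite torus}

\begin{proof}[Proof of Corollary \ref{cor-main}]
(1) Take $d=2$. By \eqref{eq-chi}, $X_\tau$ has quasi-discrete spectrum of order two, and its group of eigenvalues is $\eta(\Lambda)$. Its invariant measure on $\Omega$ is nonatomic. It is also a Borel function of $\tau$, being the limit of the empirical measures of a point that depends on $\tau$ in a Borel way. Transport the system by a fixed Borel isomorphism $\Omega\to[0,1]$, followed by the distribution function of the image measure. This gives $S_\tau$.

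\medskip

(2) We replace the groups in \eqref{eq-ext} by free ones, at the cost of one more step. Let $F$ be the free abelian group on the set $A$, and let $\alpha:F\to A$ be the natural map. Its kernel $K$ is free of infinite rank. Choose a surjective homomorphism $\kappa:K\to B_\tau$ and put $K'=\kappa^{-1}(A)$, so that $K/K'\cong C_\tau$. Since $K'$ is free, there is $\beta:K'\to F$ with $\alpha\beta=\kappa|_{K'}$.

The sequence \eqref{eq-ext} splits if and only if $\alpha\beta$ extends to a homomorphism $\psi:K\to A$. Indeed, such maps $\psi$ correspond to splittings $r$ through $\kappa-\psi=r\ell\kappa$. Since $K$ is free, we can lift $-\psi$ to $F$. So \eqref{eq-ext} splits if and only if
\begin{equation}\label{eq-free}
\text{there is a homomorphism }u:K\to F\text{ with }(u+\beta)(K')\subset K.
\end{equation}

On the free abelian group $D=K'\oplus K\oplus F$ define
$$N_\beta(k',k,f)=(0,k',k+\beta k'),\qquad N_0(k',k,f)=(0,k',k).$$
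Both maps have cube zero and kernel $F$. Let $\eta$ be a fixed injective character of $F$, extended trivially to the other two summands. We claim that \eqref{eq-free} holds if and only if $D$ has an automorphism $\phi$ that fixes $F$ pointwise and satisfies $\phi N_\beta=N_0\phi$.

Given $u$, take
$$\phi(k',k,f)=(k',\ k+(u+\beta)k',\ f+uk).$$
Conversely, given $\phi$, we have $N_0\phi(0,k,0)=(0,0,k)$. So $\phi(0,k,0)=(0,k,uk)$ for some homomorphism $u:K\to F$. Then
$$N_0\phi(k',0,0)=\phi(0,k',\beta k')=(0,k',(u+\beta)k').$$
The last coordinate of any element of $N_0D$ lies in $K$, so \eqref{eq-free} holds.

By Lemmas \ref{lem-affine} and \ref{lem-tree}, the systems $X(D,N_\beta,\eta)$ and $X(D,N_0,\eta)$ are isomorphic, in either sense, if and only if $\tau$ has an infinite branch. A basis of $D$ identifies $\widehat D$ with $(\R/\Z)^\N$.

All the choices can be made Borel in $\tau$. Let $\kappa$ send a fixed basis of $K$ to the elements of $B_\tau$, listed in a fixed order of $V$. Take an echelon basis of $K'$ and lifts defining $\beta$, always choosing the first available element. The resulting pair of affine maps depends on $\tau$ in a Borel way. Both relations are clearly analytic, so they are complete analytic.
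\end{proof}

\end{document}
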